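\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=.85in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Sine}{\mathcal S}
\newcommand{\Jac}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\cc}{\mathfrak c}
\newcommand{\sa}{\mathsf a}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Local limits of Jacobi growth and discrete log--gases\\ for every Jack parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
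\begin{document}
\maketitle

\begin{abstract}
For every Jack parameter $\theta>0$ we construct a family of stationary point processes on $\Z$ which equals the discrete sine family when $\theta=1$. We prove that it is the bulk limit, with no averaging over the position, of the Jack--Plancherel measure, of discrete beta--ensembles with general potentials, and of the Jacobi growth process with parameter $\theta$. At the wall of the growth process we obtain a second family, which extends the discrete Jacobi process.

These results follow from one local equilibrium theorem for non--intersecting walks with general initial data. Its proof is a coupling, and uses no determinantal or Pfaffian structure.
\end{abstract}

Borodin, Okounkov and Olshanski \cite{BOO} (2000) proved that the boundary of a large Plancherel--distributed Young diagram looks locally like the discrete sine process. This process was later shown to be universal for discrete orthogonal polynomial ensembles \cite{BKMM}, non--intersecting walks \cite{GP} and lozenge tilings \cite{Agg}. Next to a wall it is replaced by the discrete Jacobi process. Borodin--Kuan \cite{BK} found the latter in the Plancherel measures of $O(\infty)$, and Cerenzia--Kuan \cite{CK} (2016) obtained it for all Jacobi parameters from their Jacobi growth process. They also predicted the bulk limit of that process from a formal calculation.

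All of this concerns one value of a parameter. The polynomials behind \cite{CK} are the case $\theta=1$ of the BC--type Jacobi polynomials studied by Okounkov--Olshanski \cite{OO}, where real and quaternionic Grassmannians correspond to $\theta=1/2$ and $\theta=2$. The same parameter deforms the Plancherel measure into the Jack--Plancherel measure \cite{K}. It deforms orthogonal polynomial ensembles into the discrete beta--ensembles of Borodin--Gorin--Guionnet \cite{BGG}, whose inverse temperature is $2\theta$. For general $\theta$, the macroscopic fluctuations of these last two models are known \cite{DF,BGG}. Guionnet--Huang \cite{GH} proved rigidity and soft--edge universality, and Xu \cite{X} recently studied the soft edge at several times. The values $\theta=1/2,2$ have Pfaffian structure in some models, see \cite{BS}.

At a soft edge the lattice disappears in the limit, so one can compare with continuous log--gases. In the bulk the lattice survives. The limit therefore cannot be the continuous sine process of \cite{VV,BEY}, and we know of no earlier proof that a bulk limit exists for general $\theta$ in any of these models. This paper proves that it exists and is universal, and does the same at the wall.

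Here is the growth model. Fix $\theta>0$ and $\alpha,\beta>-1$ with
\begin{equation}\label{range}
\alpha+\beta+2>|\theta-1| .
\end{equation}
This is no restriction when $\theta=1$. Put $\sigma=(\alpha+\beta+1)/2$, and encode a partition $\lambda_1\ge\dots\ge\lambda_n\ge0$ by $\xi_i=\lambda_i+\theta(n-i)+\sigma$. In the \emph{Jacobi walk}, $\xi_i$ jumps to $\xi_i\pm1$ at rate
\begin{equation}\label{jacobirate}
V(\pm\xi_i)\prod_{j\ne i}\frac{(\xi_i\pm\theta)^2-\xi_j^2}{\xi_i^2-\xi_j^2},
\qquad V(\xi)=\frac{(\xi+\sigma)(2\xi+\alpha-\beta+1)}{2\xi(2\xi+1)} .
\end{equation}
Jumps that would leave the set of partitions have rate zero, and $V(\sigma)$ means $2(\alpha+1)/(\alpha+\beta+2)$. These rates are the Pieri coefficients \cite{vD} of the Jacobi polynomials $\Phi_\lambda$ normalized by $\Phi_\lambda(1,\dots,1)=1$. Started from $\lambda=0$, the walk has at time $t$ the law given by the expansion of $\prod_ie^{t(x_i-1)}$ in the $\Phi_\lambda$. We call this \emph{Jacobi growth}. When $\theta=1$ it is a single level of the process of \cite{CK}.

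The proof borrows several ideas. The description of jump rates as residues is Kerov's \cite{K}. Walks without a wall appear in Gorin--Shkolnikov \cite{GS}, and Huang \cite{H} derived their hydrodynamic equation. Following a Stieltjes transform along characteristics is the method of Huang--Landon \cite{HL}, and Bourgade \cite{Bou} applied it to the difference of two coupled Dyson Brownian motions. The role of a slowly fluctuating global shift is familiar from fixed--energy universality \cite{BEYY,LSY}. On the lattice there is no common Brownian noise, and the basic coupling of attractive systems \cite{L} lets two separated interfaces fluctuate independently. We repair this by pairing the unmatched jumps through monotone transport. The long range of the interaction then makes discrepancies of opposite signs annihilate at a polynomial rate.

Our results concern one level at one time. We do not compute the correlation functions of the limits for $\theta\neq1$, and we do not treat the critical time at which the wall unfreezes.

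\section{Rods and holes}

A \emph{configuration} is a tiling of $\R$ by intervals of length $\theta$, called rods, and intervals of length $1$, called holes. Unless stated otherwise there are finitely many rods. The tiles are numbered consecutively by integers, called \emph{sites}, and $\X\subset\Z$ is the set of sites of the rods. A jump exchanges a rod with an adjacent hole and leaves all other tiles alone.

Let $\varrho$ be the indicator function of the rods. For $z$ in the upper half--plane $\HH$ put
\[
m(z)=\int\frac{\varrho(x)\,dx}{x-z},\qquad
G(z)=e^{-m(z)}=\prod_{\xi}\frac{z-\xi+\theta/2}{z-\xi-\theta/2},\qquad
P_z(x)=\Im\frac1{x-z},
\]
where $\xi$ runs over the centers of the rods. Since $0\le\Im m\le\pi$, we have
\begin{equation}\label{residues}
G(z)=1+\sum_c\frac{r_c}{z-c},\qquad \frac1{G(z)}=1+\sum_c\frac{l_c}{c-z},\qquad r_c,l_c>0 .
\end{equation}
The first sum is over the points $c$ with a rod on the left and a hole on the right. The second is over the points with the opposite arrangement. We call all these points \emph{corners}.

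Given functions $a(\cdot),b(\cdot):\R\to[0,C_0]$, the \emph{$\theta$--walk} makes a right jump at $c$ at rate $a(c)r_c/\theta$ and a left jump at $c$ at rate $b(c)l_c/\theta$. For the rod centered at $\xi$ these rates are
\begin{equation}\label{rates}
a(\xi+\tfrac\theta2)\prod_{\xi'\ne\xi}\frac{\xi-\xi'+\theta}{\xi-\xi'},\qquad
b(\xi-\tfrac\theta2)\prod_{\xi'\ne\xi}\frac{\xi-\xi'-\theta}{\xi-\xi'} .
\end{equation}
When $b\equiv0$ we also allow all tiles far to the left to be rods. Then $G$ is a fixed positive multiple of the ratio of monic polynomials with these corners as poles and zeros, $m=-\log G$, and the first formula in \eqref{residues} holds without the constant term.

The \emph{height function} $h$ is a primitive of $\varrho$. Its graph is a lattice path with steps $(\theta,\theta)$ and $(1,0)$. The cells of this lattice are called \emph{boxes}, and $x_\square$ is the abscissa of the center of a box. Put $\kappa=(1-\theta)/2$. A right jump at $c$ removes from under the graph a box with $x_\square=c+\kappa$. A left jump at $c$ adds a box with $x_\square=c-\kappa$. Let $u$ be the sum of independent uniform variables on $[-\frac12,\frac12]$ and $[-\frac\theta2,\frac\theta2]$, and write $\langle\cdot\rangle$ for the average over $u$. Adding a box changes
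\begin{equation}\label{box}
\int h\varphi\ \text{ by }\ \theta\langle\varphi(x_\square+u)\rangle,\qquad\quad
m(z)\ \text{ by }\ \theta\langle(x_\square+u-z)^{-2}\rangle .
\end{equation}
If site $0$ begins at $(x,h)=(0,0)$ at some time, then at all times the tile that begins at $x$ has site
\begin{equation}\label{site}
k=x+(\theta^{-1}-1)h(x).
\end{equation}
If rods cover a fraction $\rho$ of the line, they occupy a fraction $\rho/\omega$ of the sites, where
\[
\omega=\rho+\theta(1-\rho).
\]

In the Jacobi walk the rods are centered at the $\xi_i$, the tiles fill $[\sigma-\theta/2,\infty)$, and $\X=\{\lambda_i+n-i\}\subset\Z_{\ge0}$. In this case we let $\varrho$ be the sum of the indicators of the rods and of their mirror images in $0$, and we take $h$ odd. Then $G(-z)=1/G(z)$. For generic parameters the rate \eqref{jacobirate} equals
\begin{equation}\label{jacobires}
\frac1\theta\operatorname*{Res}_{z=\pm\xi_i+\theta/2}\sa(z)G(z),\qquad
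\sa(\xi+\tfrac\theta2)=\frac{(\xi+\sigma)(2\xi+\alpha-\beta+1)}{(2\xi+\theta)(2\xi+1)} .
\end{equation}
The function $\sa$ has its poles at $0$ and $-\kappa$, and $\sa(z)=\frac12+O(1/|z|)$ at infinity. Condition \eqref{range} says that every corner at which a rod can jump lies in $(0,\infty)$.

In all cases $0\le\varrho\le2$, and so
\begin{equation}\label{trivial}
|m'(z)|\le 2\pi/\Im z .
\end{equation}
For constants $a,b\ge0$ we write $f(m)=ae^{-m}+be^m$. If $a+b>0$ and $0<\Im w<\pi$, then
\[
v:=\Im f'(w)>0 .
\]

\section{Statement of the main results}

Fix $\gamma\in(0,\frac12]$ and a compact set of triples $(w,a,b)$ with $0<\Im w<\pi$, $a,b\ge0$ and $a+b>0$. Constants may depend on these data and on $\theta,\alpha,\beta,C_0$. We write $\rho=\Im w/\pi$, and $m_t,h_t,\X(t)$ for the state at time $t$.

\begin{definition}\label{flat}
A walk with a deterministic initial state is \emph{$\delta$--flat at scale $L$}, with parameters $(w,a,b)$, if
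\[
|m_0(z)-w|\le\delta\qquad\text{whenever } |z|\le L/\delta,\ \Im z\ge\delta L,
\]
and one of the following holds.
\begin{itemize}
\item[(B1)] It is a $\theta$--walk, site $0$ begins at the origin, $a(0)=a$, $b(0)=b$, and
\[
|a(c)-a(c')|+|b(c)-b(c')|\le\delta\,(|c-c'|/L)^\gamma\qquad\text{for }|c|,|c'|\le L/\delta .
\]
\item[(B2)] It is a Jacobi walk, translated and renumbered so that site $0$ begins at the origin. The wall is at distance at least $L/\delta$, and $a=b=\frac12$.
\item[(W)] It is a Jacobi walk in its original coordinates, $w=i\pi\rho$, and $a=b=\frac12$.
\end{itemize}
We call (B1) and (B2) the bulk case, and (W) the wall case.
\end{definition}

Nothing is assumed about the initial state at scales below $\delta L$.

\begin{thm}[Local Equilibrium]\label{main}
For $0<\rho<1$ there are point processes $\Sine_{\theta,\rho}$ on $\Z$ and $\Jac^{\alpha,\beta}_{\theta,\rho}$ on $\Z_{\ge0}$, weakly continuous in $\rho$, with the following properties. The process $\Sine_{\theta,\rho}$ is translation invariant, has density $\rho/\omega$, and depends only on $\theta$ and $\rho$.

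There are $\cc,\delta_0,C>0$ such that, if a walk is $\delta$--flat at scale $L\ge C$ in the bulk and $L^{-1}\le\delta\le\delta_0$, then the law of $\X(L)\cap[-L^\cc,L^\cc]$ is within total variation distance $L^{-\cc}$ of its law under a mixture of the processes
\[
\Sine_{\theta,\rho'},\qquad |\rho'-\rho|\le C(\delta+L^{-\cc}).
\]
At the wall the same holds with $\Jac^{\alpha,\beta}_{\theta,\rho'}$. In particular, if $L\to\infty$ and $\delta\to0$, then $\X(L)$ converges in law to $\Sine_{\theta,\rho}$ or to $\Jac^{\alpha,\beta}_{\theta,\rho}$, respectively.
\end{thm}

We apply this to three models. For $\tau>0$ and $z\in\HH$, let $\Omega(z)$ be the unique solution in $\HH$ of
\begin{equation}\label{cubic}
z=\theta\,\frac{1+\Omega}{1-\Omega}-\frac\tau2\Bigl(\Omega-\frac1\Omega\Bigr),
\end{equation}
and put $\rho(x)=\pi^{-1}\arg\Omega(x+i0)$.

\begin{thm}[Bulk and Edge Limits: Jacobi Growth]\label{growth}
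Let $\X_n$ be Jacobi growth with $n$ particles at time $\tau n$, and let $n\to\infty$.
\begin{enumerate}
\item Let $x>0$ satisfy $0<\rho(x)<1$, and let $k_n$ be integers with $k_n/n\to x+(\theta^{-1}-1)\int_0^x\rho(y)dy$. Then $\X_n-k_n$ converges in law to $\Sine_{\theta,\rho(x)}$.
\item If $\tau>\theta/2$, then $\X_n$ converges in law to $\Jac^{\alpha,\beta}_{\theta,\rho}$, where $\cos\pi\rho=1-\theta/\tau$.
\end{enumerate}
\end{thm}

The discrete beta--ensemble with weight $W_N:\R\to[0,\infty)$ is the probability measure on integer vectors $\lambda_1\ge\dots\ge\lambda_N$ proportional to
\begin{equation}\label{gas}
\prod_{i<j}\frac{\Gamma(\xi_i-\xi_j+1)\Gamma(\xi_i-\xi_j+\theta)}{\Gamma(\xi_i-\xi_j)\Gamma(\xi_i-\xi_j+1-\theta)}\prod_iW_N(\xi_i),\qquad \xi_i=\lambda_i+\theta(N-i).
\end{equation}

\begin{thm}[Bulk Universality: Discrete Beta--Ensembles]\label{ensembles}
Suppose that $N^{-1}\sum_i\delta_{\xi_i/N}$ converges weakly in probability to a probability measure $\mu$. Let $x\in\R$ be such that
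\begin{enumerate}
\item the functions $y\mapsto\log\bigl(W_N(Ny+1)/W_N(Ny)\bigr)$ are bounded in the H\"older norm $C^\gamma$ on a neighborhood of $x$;
\item $\theta\int\mu(dy)/(y-z)$ has a finite nontangential limit $w$ at $x$, with $\rho=\Im w/\pi\in(0,1)$.
\end{enumerate}
If $k_N$ are integers with $k_N/N\to x+(1-\theta)\mu((-\infty,x])$, then $\{\lambda_i+N-i-k_N\}$ converges in law to $\Sine_{\theta,\rho}$.
\end{thm}

The law of large numbers assumed here is standard, see \cite{BGG}. The second condition holds at almost every point where the density of $\mu$ lies strictly between $0$ and $1/\theta$, and at every such point where the density is H\"older continuous. The weight need not be analytic, and the support of $\mu$ need not be connected.

The Jack--Plancherel measure gives a partition $\lambda$ of $n$ the probability
\[
n!\,\theta^n\prod_{\square\in\lambda}\bigl(\mathrm{arm}(\square)+\theta\,\mathrm{leg}(\square)+1\bigr)^{-1}\bigl(\mathrm{arm}(\square)+\theta\,\mathrm{leg}(\square)+\theta\bigr)^{-1}.
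\]

\begin{thm}[Bulk Limit: Jack--Plancherel Measure]\label{plancherel}
Let $0<\phi<\pi$, and let $k_n$ be integers with
\[
\frac{k_n}{\sqrt{\theta n}}\to2\cos\phi+\frac2\pi\Bigl(1-\frac1\theta\Bigr)(\sin\phi-\phi\cos\phi).
\]
Then $\{\lambda_i-i-k_n:i\ge1\}$ converges in law to $\Sine_{\theta,\phi/\pi}$.
\end{thm}

\begin{remark}
Comparing Theorem \ref{plancherel} with \cite{BOO} identifies $\Sine_{1,\rho}$ as the discrete sine process. Comparing Theorem \ref{growth} with \cite{CK} identifies $\Jac^{\alpha,\beta}_{1,\rho}$ as the discrete Jacobi process on one level.
\end{remark}

Section 3 derives the evolution equation of $m$. Section 4 shows that a flat walk becomes rigid. Section 5 couples any two rigid walks so that they coincide on a large window. Section 6 constructs the limits and treats the three models.

\section{Some auxiliary results}

The first lemma is a form of Pleijel's inversion formula \cite{P}. The \emph{spectral measure} of a holomorphic function $F$ on $\HH$ with $\Im F\ge0$ is the weak limit of $\pi^{-1}\Im F(x+i\eta)dx$ as $\eta\downarrow0$.

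\begin{lemma}\label{pleijel}
Let $F$ have spectral measure $\mu$. Let $2\le K\le R$ and $|F_0|\le C$. Suppose that $|F(z)-F_0|\le CK/\Im z$ when $|\Re z|\le R$ and $K\le\Im z\le R$. Then, for $-R\le x\le y\le R$,
\[
\pi\mu([x,y])=(y-x)\Im F_0+O(K\log R).
\]
\end{lemma}

\begin{proof}
With $z_1=x+iK$ and $z_2=y+iK$ we have
\[
\Bigl|\pi\mu([x,y])-\Im\int_{z_1}^{z_2}F+K\Re\bigl(F(z_2)-F(z_1)\bigr)\Bigr|\le CK\Im\bigl(F(z_1)+F(z_2)\bigr).
\]
Indeed, the left side vanishes for a real affine function. For a point mass the inequality follows from $|\vartheta-\sin\vartheta\cos\vartheta|\le C\sin^2\vartheta$ on $[-\frac\pi2,\frac\pi2]$. The Herglotz representation gives the general case. Now subtract $F_0$, and deform the path so that it goes up to height $R$, across, and down.
\end{proof}

\begin{lemma}\label{wallsum}
Let $\psi$ be an odd function on $\R$ that is holomorphic near a sufficiently large fixed interval $[-C,C]$. In the Jacobi walk,
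\[
\theta\sum_{\rm right\ jumps}{\rm rate}\cdot\psi(x_\square)-\theta\sum_{\rm left\ jumps}{\rm rate}\cdot\psi(x_\square)
=\sum_{\rm real\ poles}\operatorname{Res}\ \sa(\zeta)G(\zeta)\psi(\zeta+\kappa)-C_1\frac{\psi(\kappa)}\kappa .
\]
Here $C_1=(\sigma-\theta/2)(\alpha-\beta+1-\theta)/4$, and $\psi(\kappa)/\kappa$ means $\psi'(0)$ if $\kappa=0$.
\end{lemma}

\begin{proof}
Take generic parameters first. By \eqref{jacobires} and the oddness of $\psi$, the poles of $G$ give the left side. The pole of $\sa$ at $-\kappa$ gives nothing, because $\psi(0)=0$. The pole at $0$ gives $C_1\psi(\kappa)/\kappa$, because $G(0)=1$. For a fixed partition both sides are continuous in the parameters, since the residues near the origin sum to a contour integral.
\end{proof}

Let $\mathcal B_t(z)$ be the drift of $m_t(z)$, that is, the generator of the walk applied to $m(z)$.

\begin{lemma}\label{evolution}
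Let $\eta=\Im z\ge C$.
\begin{enumerate}
\item The sum of ${\rm rate}\cdot P_z(c)$ over all possible jumps, mirror images included, is at most $Ce^{|\Re m(z)|}$.
\item For a $\theta$--walk, and any constants $a,b$ in the ranges of $a(\cdot),b(\cdot)$,
\begin{equation}\label{burgers}
\mathcal B=f'(m)m'+O\Bigl(\frac{e^{|\Re m|}}{\eta^2}\Bigr)
+O\Bigl(\sum_c\frac{|a(c)-a|\,r_c}{|c-z|^2}+\sum_c\frac{|b(c)-b|\,l_c}{|c-z|^2}\Bigr).
\end{equation}
For a Jacobi walk this holds with $a=b=\frac12$ and without the last term.
\item Fix $\eps>0$. For large $L$, the following has probability at least $1-L^{-10}$. For all $z$ with $|z|\le L^3$ and $\eta\ge C$, and all $[s,t]\subset[0,L]$ on which $|\Re m(z)|\le\log\log L$,
\[
\Bigl|m_t(z)-m_s(z)-\int_s^t\mathcal B_{t'}(z)dt'\Bigr|\le\frac{L^\eps}\eta\Bigl(1+\frac{t-s}\eta\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a $\theta$--walk, the first claim is the imaginary part of \eqref{residues}. The same argument works for a Jacobi walk in which no rod overlaps its mirror image, because its rates are then at most $Cr_c$ and $Cl_c$. By \eqref{range}, an overlap can only come from a rod at $\sigma$, whose rate is at most $V(\sigma)$. Delete that rod and its image. This changes $m(z)$ by $O(1)$, and the other rates are bounded by a constant times the new residues.

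For a $\theta$--walk, \eqref{box} and the first claim give
\[
\mathcal B=-\sum_c\frac{a(c)r_c}{(c-z)^2}+\sum_c\frac{b(c)l_c}{(c-z)^2}+O(e^{|\Re m|}\eta^{-2}).
\]
With constant coefficients the two sums equal $(aG+b/G)'=f'(m)m'$. For a Jacobi walk, apply Lemma \ref{wallsum} to $\psi(x)=\langle(x+u+z)^{-2}-(x+u-z)^{-2}\rangle$. The sum of all residues is zero, so
\[
\mathcal B=\bigl\langle(\sa G)'(z-\kappa-u)-(\sa G)'(-z-\kappa-u)\bigr\rangle+O(|z|^{-3}).
\]
The second claim follows from $G(-z)=1/G(z)$, \eqref{trivial} and Cauchy's estimates.

For the third, fix $z$ and keep only the jumps and the drift that occur while $|\Re m(z)|\le1+\log\log L$. The resulting martingale has jumps $O(\eta^{-2})$, and its bracket grows at rate $O(\eta^{-3}\log L)$. By Freedman's inequality, its oscillation on a time interval of length $\eta$ exceeds $L^{\eps/2}/\eta$ with probability smaller than any power of $L$. Take a union bound over a cover of $[0,L]$ by such intervals and over a grid of mesh $L^{-10}$. This suffices because, by \eqref{trivial} and the first claim, the quantity to be bounded is locally $L^2$--Lipschitz in $z$.
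\end{proof}

\section{Rigidity of flat walks}

\subsection{Decay of oscillations}

\begin{proposition}\label{regular}
There are $A,\delta_0,C>0$ with the following property. Fix $\eps>0$, let $L$ be large, and let $L^{\gamma/4}\le M\le L^{\gamma/2}$. Consider a walk that is $\delta$--flat at scale $L$, with $L^{-1}\le\delta\le\delta_0$. With probability at least $1-L^{-9}$, site $0$ stays in $[-AL,AL]$ up to time $L$, and
\begin{equation}\label{locallaw}
|m_t(x+z)-m_{t_0}(x+iM)|\le\frac{L^{3\eps}}{\Im z},\qquad
|m_{t_0}(x+iM)-w|\le C\delta+\frac{L^{3\eps}}M
\end{equation}
for all $|x|\le AL$, all $z\in\HH$ with $|z|\le4M$, and all $t_0,t\in[L/2,L]$ with $|t-t_0|\le M$.
\end{proposition}

\begin{proof}
We may take $\eps$ small. We work on the event in part 3 of Lemma \ref{evolution}.

\emph{Step 1: large scales.} By part 1 of that lemma, $|\mathcal B(iy)|\le Ce^{|\Re m(iy)|}/y$. Hence, for a large constant $A_0$ and $A_0L\le y\le L/\delta$, the value $m_t(iy)$ stays within distance $1$ of $w$ up to time $L$. By \eqref{trivial}, $m_t(L\zeta)$ is then bounded for $\zeta$ in any fixed compact subset of $\HH$.

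The sum of $P_{iL}(c)$ over the jumps made before time $L$ has compensator $O(L)$ and increments at most $1/L$. It is therefore $O(L)$ outside an event of probability $L^{-10}$. Then $\int|h_t-h_0|P_{iL}=O(L)$. As height functions are Lipschitz, $h_t(0)-h_0(0)=O(L)$. By \eqref{site}, site $0$ moves by $O(L)$. This fixes $A$.

Suppose that $z=x+i\eta$ has $|z|=O(L)$, and that $\Re m_t$ is bounded on the vertical segment from $z$ to height $L/\delta$. By \eqref{residues}, the total of the $r_c$ and $l_c$ with $|c-x|\le y$ is $O(y)$ for $\eta\le y\le L/\delta$. Take $a=a(x)$ and $b=b(x)$ in \eqref{burgers}. The corners with $|c-x|>L/(2\delta)$ contribute $O(\delta/L)$ to its last term, by \eqref{residues} at height $L/\delta$. Summing the others dyadically, we obtain
\begin{equation}\label{burgers2}
\mathcal B=f'(m)m'+O\bigl(\eta^{-2}+\delta(\eta/L)^\gamma\eta^{-1}\bigr).
\end{equation}

Put $\epsilon_r=\delta(r/L)^\gamma+L^\eps/r$. Consider a space--time region whose diameter and distance to the real axis are both of order $r$, and in which \eqref{burgers2} applies. Freeze the coefficients of $f$ at a real point within distance $O(r)$ of the region. Let $\mathcal N$ be the martingale part of $m$, started at the initial time of the region. It is holomorphic in $z$, so $\mathcal N=O(\epsilon_r)$ and $\mathcal N'=O(\epsilon_r/r)$. For bounded $w_1$, along a line with velocity $-f'(w_1)$ we get
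\begin{equation}\label{line}
\frac d{dt}(m-\mathcal N)=\bigl(f'(m)-f'(w_1)\bigr)m'+O(\epsilon_r/r).
\end{equation}
Take $r=L$ and $w_1=w$, and follow such lines from time $0$. By \eqref{trivial} and Gronwall's inequality,
\begin{equation}\label{macro}
m_t(L\zeta)=w+O(\delta+L^{\eps-1}),\qquad 0\le t\le L,
\end{equation}
uniformly for $\zeta$ in any fixed compact subset of $\HH$, once $\delta$ is small enough for that set.

\emph{Step 2: iteration.} Let $\mathbf v=f'(w)$, computed with the parameters of Definition \ref{flat}. Fix $|x|\le2AL$ and $t\in[L/2,L]$. Let $e(r)$ be the diameter of the set of values of $m$ on
\[
B_r=\{(z,s):\ |z-x-r\mathbf v|\le vr/2,\ \ t-2r\le s\le t\}.
\]
Let $Q$ be a large constant, and let $L^{2\eps}\le r\le L/4$. Assume that $m$ is close to $w$ on $B_r,B_{Qr},B_{Q^2r},\dots$, up to scale $L/4$. We claim that
\begin{equation}\label{decay}
e(r/Q)\le CQ^{-1}e(r)+C_Q\bigl(e(r)^2+\epsilon_r\bigr),
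\end{equation}
where $C$ does not depend on $Q$.

Freeze the coefficients at $x$, and let $w_1$ be a value of $m$ on $B_r$. The assumption, Step 1 and \eqref{trivial} give the bounds on $\Re m$ needed for \eqref{line}, with constants depending on $Q$. Start lines with velocity $-f'(w_1)$ at time $t-r$ from the disc that defines $B_r$. Follow them up to time $t$, as long as their height is at least $vr/(4Q)$. Gronwall's inequality gives
\begin{equation}\label{firstpass}
|m-w_1|\le C_Q(e(r)+\epsilon_r)
\end{equation}
on all of them.

Since $f'(w_1)$ is close to $\mathbf v$, every point of $B_{r/Q}$ lies on such a line. The starting points of these particular lines form a set of diameter at most $Cr/Q$ in the concentric disc of half the radius. Up to their arrival in $B_{r/Q}$, they are surrounded by tubes of radius $vr/(4Q)$ in which \eqref{firstpass} holds. So $|m'|\le C_Q(e(r)+\epsilon_r)/r$ on them, by Cauchy's estimate. A second use of \eqref{line} shows that $m$ changes by at most $C_Q(e(r)^2+\epsilon_r)$ along each. Their initial values differ by at most $Ce(r)/Q$, again by Cauchy's estimate. This proves \eqref{decay}.

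Choose $Q$ with $2C/Q\le Q^{-3/4}$, and then choose $\delta_0$ small. Start from any $r\in[L/(4Q),L/4]$, where \eqref{macro} applies. Since $\gamma\le\frac12$, induction with \eqref{decay} and \eqref{firstpass} gives
\begin{equation}\label{osc}
e(r)\le C\epsilon_r,\qquad |m-w|\le C(\delta+L^\eps/r)\ \text{ on }B_r,\qquad L^{2\eps}\le r\le L/4 .
\end{equation}
The second bound maintains the assumption of the induction.

For $r=O(M)$ we have $\epsilon_r=O(L^\eps/r)$. Hence $|m_t'(z)|\le CL^{2\eps}/(\Im z)^2$ at all heights $O(M)$: this follows from \eqref{osc} above height $CL^{2\eps}$, and from \eqref{trivial} below it. At height $M$, \eqref{osc} also bounds the change of $m$ during a time $M$ by $CL^\eps/M$. Integrating $m_t'$ vertically to height $M$ and then horizontally gives \eqref{locallaw}.
\end{proof}

\subsection{Rigid walks}

We now discard all information about the configuration outside a window. Put
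\[
J=[-2M,2M],\qquad T=M^{1/2},\qquad K=M^\eps .
\]
Given parameters $(w,a,b)$ and a Lipschitz function $g$ on $J$, define
\[
m_g(z)=w+\int_J\frac{g'(x)\,dx}{x-z},\qquad G_g=e^{-m_g}.
\]
We extend these functions to the lower half--plane by reflection. If $g=O(K)$, integration by parts gives $m_g=w+O(K/\Im z)$ on $\HH$, and
\begin{equation}\label{parts}
m_g(z)=w+\int_J\frac{g(x)\,dx}{(x-z)^2}+O(K/M),\qquad z\in\HH,\ |z|\le\tfrac32M .
\end{equation}

A \emph{profile} of a configuration is a function $g(x)=h(x)-\rho x+{\rm const}$, taken odd in the wall case. For a profile, $G_g$ is the function obtained when $\varrho$ is replaced by the constant $\rho$ outside $J$. It has the same zeros and poles as $G$ inside $J$. The \emph{model rates} are the jump rates computed from $G_g$ in place of $G$. We use the constant coefficients $a,b$ in the bulk and the function $\sa$ at the wall.

\begin{definition}\label{rigid}
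A state of a walk is \emph{rigid} if the following two conditions hold.
\begin{enumerate}
\item $|h(x)-h(0)-\rho x|\le K$ on $J$.
\item At every corner with $|c|\le\frac54M$, the true rate is obtained from the model rate by changing $a$ or $b$ by at most $K/M$. At the wall, it is obtained by multiplying by a factor within $K/M$ of $1$.
\end{enumerate}
A walk on the time interval $[-T,0]$ is \emph{rigid} if, with probability at least $1-1/M$, all its states are rigid. In the bulk we also require that site $0$ begin at $(x,h)=(0,0)$ at time $-T$.
\end{definition}

\begin{corollary}\label{becomesrigid}
In the setting of Proposition \ref{regular}, condition on the state at time $L-T$. Shift time by $L$, and in the bulk move the origin to site $0$. Outside a set of states of probability $1/L$, the resulting walk is rigid, with parameters within $C(\delta+K/M)$ of $(w,a,b)$. If $\delta\le1/M$, one can use the parameters $(w,a,b)$ themselves.
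\end{corollary}

\begin{proof}
Apply the proposition with a much smaller $\eps$, and write $K_0$ for the resulting value of $L^{3\eps}\log M$. Let $x$ be the new origin. As parameters take $m_{L-T}(x+iM)$ and the values of the coefficients at $x$, or $\frac12,\frac12$ for a Jacobi walk. At the wall $m_{L-T}(iM)$ is imaginary by symmetry. If $\delta\le1/M$, then \eqref{locallaw} allows the original parameters instead.

Lemma \ref{pleijel}, applied to $m_t$, gives the first condition with $O(K_0)$ in place of $K$. The function $m_t-m_g$ extends holomorphically to $|z|<2M$, and it is $O(K_0/|\Im z|)$ there. On the circle $|z|=R=\frac32M$ we have $|z^2-R^2|=2R|\Im z|$. The maximum principle for $(z^2-R^2)(m_t-m_g)$ therefore gives $m_t-m_g=O(K_0/M)$ for $|z|\le\frac54M$. In the bulk, the coefficients are within $O(1/M)$ of the chosen constants on this range. This gives the second condition. Markov's inequality handles the conditioning.
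\end{proof}

\section{Coupled dynamics}

\begin{thm}\label{coupling}
There are $\cc>0$ and $0<\eps<\cc/2$ such that the following holds for large $M$. Two rigid walks with the same parameters, both in the bulk or both at the wall, can be coupled so that their sets $\X(0)$ agree on $[-M^\cc,M^\cc]$ with probability at least $1-M^{-\cc}$.
\end{thm}

The two walks have the same $\theta$, and at the wall the same $\alpha,\beta$. In the bulk they may be different models. We treat the bulk first.

\subsection{Transport along a characteristic}

Let $g=O(K)$ satisfy $0\le\rho+g'\le1$. Let $\mu_g^+$ and $\mu_g^-$ be the spectral measures of $-aG_g$ and $b/G_g$. For a profile, their atoms inside $J$ are $\theta$ times the model rates. For $g=0$ they have constant densities $j_+$ and $j_-$, with $\pi(j_++j_-)=v$. Lemma \ref{pleijel} gives
\begin{equation}\label{discrepancy}
\mu_g^\pm([x,y])=j_\pm(y-x)+O(K\log M),\qquad -\tfrac54M\le x\le y\le\tfrac54M .
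\end{equation}
The true rates of a rigid state satisfy the same estimate.

Put $j=j_--j_+$. From now on we use the profile
\[
g_t(x)=h_t(x)-\rho x-j(t+T).
\]
Let $x_*$ solve $x_*+(\theta^{-1}-1)(\rho x_*+jT)=0$. By \eqref{site}, this is the predicted position of site $0$ at time $0$. Define
\[
z_t=x_*+iK^2-tf'(w),\qquad \eta_t=\Im z_t=K^2+v|t|,\qquad -T\le t\le0 .
\]
Then $|z_t|=O(T)$.

Fix a smooth function $\chi$ on $\mathbb C$ that equals $1$ for $|\zeta|\le M/2$ and $0$ for $|\zeta|\ge M$. We take it even and $[0,1]$--valued on $\R$, with $|\bar\partial\chi(\zeta)|\le C|\Im\zeta|^5M^{-6}$. It is obtained by rescaling an almost analytic extension of a fixed cutoff function. Put $\varphi_t=\chi P_{z_t}$ and
\[
\D(g)=\int g\,\partial_t\varphi_t-\int\langle\varphi_t(c+\kappa+u)\rangle\mu_g^+(dc)+\int\langle\varphi_t(c-\kappa+u)\rangle\mu_g^-(dc).
\]
Note that $\D(0)=j\int\varphi_t$. By \eqref{box}, in a rigid state the drift of
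\[
\Theta_t=\int g_t\varphi_t
\]
is $\D(g_t)-\D(0)+O(K/M)$.

\begin{lemma}\label{linear}
For any two functions $g,\tilde g$ as above,
\[
|\D(g)-\D(\tilde g)|\le\frac{CK}{\eta_t^2}\int|g-\tilde g|\varphi_t+\frac{CK}M .
\]
\end{lemma}

\begin{proof}
Drop the index $t$. For real $d=O(1)$, the Cauchy--Pompeiu formula gives
\begin{equation}\label{pompeiu}
\int\frac{\chi(c+d)}{z-c-d}\,\mu_g^+(dc)=aG_g(z-d)+\frac a\pi\int_{\mathbb C}\frac{\bar\partial\chi(\zeta)\,G_g(\zeta-d)}{\zeta-z}\,d^2\zeta .
\end{equation}
There is a similar formula for $\mu_g^-$ and $b/G_g$.

On the support of $\bar\partial\chi$ we have $|\zeta-z|\ge M/4$. The bound $|g'|\le2$ gives $|G_g|^{\pm1}\le(CM/|\Im\zeta|)^4$ there. Also $|m_g-m_{\tilde g}|\le CK/|\Im\zeta|$. So the area integrals for $g$ and $\tilde g$ differ by $O(K/M)$.

Write $U=\int|g-\tilde g|\varphi$ and $D(z)=\int_J(g-\tilde g)(x-z)^{-2}dx$. Then $|D(z)|\le U/\eta+CK/M$. By \eqref{parts},
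\[
(m_g-m_{\tilde g})(z-d)=D(z)+O(U/\eta^2+K/M).
\]
Both $m_g$ and $m_{\tilde g}$ equal $w+O(K/\eta)$ at $z-d$. Take imaginary parts in \eqref{pompeiu} and its companion. The last two terms of $\D$ then contribute
\[
\Im\bigl(f'(w)D(z)\bigr)+O(KU/\eta^2+K/M)
\]
to the difference. Since $\partial_t\varphi=-\chi\Im\bigl(f'(w)(x-z)^{-2}\bigr)$, the first term of $\D$ cancels the main part, up to $O(K/M)$.
\end{proof}

\subsection{The mean height modulo a lattice translation}

Translating the graph of $h$ by the lattice vector $(1-\theta,-\theta)$ preserves the numbering of sites and lowers the profile by $\omega$. We show that, modulo such translations, the mean height forgets its initial value. Put $s=M^{1/4}$.

\begin{lemma}\label{phase}
With probability at least $1-2/M$, all states are rigid and $\sup_J|g_t|\le20K$ for all $t$. There is $\cc_1>0$ such that, for all small $\eps$, the distribution function of $\Theta_{-s}$ modulo $\pi\omega$ is within $M^{-\cc_1}$ of the uniform one.
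\end{lemma}

\begin{proof}
Stop when the state ceases to be rigid or $\sup_J|g_t|$ exceeds $20K$. Until then, Lemma \ref{linear} bounds the drift of $\Theta$ by $C(K^2/\eta_t^2+K/M)$, whose integral is $O(1)$. The jumps of $\Theta$ are $O(1/\eta_t)$. Since $\int P_z^2=\pi/(2\eta)$, summation by parts with \eqref{discrepancy} shows that the bracket of $\Theta$ grows at rate
\[
q_t+O(K^2/\eta_t^2),\qquad q_t=\frac{\theta v}{2\eta_t}.
\]
The total bracket is $O(\log M)$. In a rigid state $\sup_J|g_t|\le2K+|\Theta_t|/3$, and $|\Theta_{-T}|\le\pi K$. Freedman's inequality now gives the first claim.

After the stopping time, continue $\Theta$ by an independent Brownian motion with variance rate $q_t$. For an integer $k\ge1$, put $\nu=2k/\omega$ and $F(t)=\E e^{i\nu\Theta_t}$. Taylor expansion in Dynkin's formula gives
\[
F'(t)=-\tfrac12\nu^2q_tF(t)+O\bigl(k^3(K^2/\eta_t^2+K/M)\bigr).
\]
Therefore
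\[
|F(-s)|\le(\eta_{-s}/\eta_{-T})^{\theta k^2/\omega^2}+Ck^3K^2/s .
\]
The ratio $\eta_{-s}/\eta_{-T}$ is of order $M^{-1/4}$. The Erd\H os--Tur\'an inequality, with $k\le M^{1/20}$, gives the second claim.
\end{proof}

Denote the second walk by a tilde. Couple the two walks up to time $-s$ through the quantiles of $\Theta_{-s}$ and $\tilde\Theta_{-s}$ modulo $\pi\omega$. Outside the exceptional events of the lemma, there is then an integer $p=O(K)$ with $\Theta_{-s}-\tilde\Theta_{-s}+p\pi\omega=O(M^{-\cc_1})$.

Translate the second walk by $p(1-\theta,-\theta)$. This does not change $\tilde\X$. It changes $\tilde\Theta_{-s}$ by $-p\pi\omega+O(K^2/s+Ks/M)$. The window moves by $O(K)$ relative to the walk, which changes the model rates by factors $1+O(K/M)$. So the rigidity bounds persist for $|c|\le\frac65M$, with $K$ replaced by $CK$. After the translation, put
\[
I_t=\int(g_t-\tilde g_t)\varphi_t,\qquad U_t=\int|g_t-\tilde g_t|\varphi_t .
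\]
Decreasing $\cc_1$ if necessary, we have
\begin{equation}\label{start}
|I_{-s}|\le CM^{-\cc_1},\qquad U_{-s}\le CK .
\end{equation}

\subsection{Annihilation of discrepancies}

On $[-s,0]$ we couple the jumps at boxes with $|x_\square|\le\frac98M$ as follows. If both walks can remove the same box, they do so together at the smaller of the two rates. The leftover removal rates form two finite measures on disjoint sets of boxes. Order the boxes by abscissa, pair the two measures by quantiles from the left, and let paired jumps occur simultaneously. Any surplus jumps occur alone. Additions of boxes are coupled in the same way, and all other jumps are independent.

We kill the pair when either walk violates the first claim of Lemma \ref{phase}. This has probability at most $4/M$.

\begin{lemma}\label{annihilation}
Before the killing time:
\begin{enumerate}
\item the drift of $I_t$ is $O(K^2/\eta_t^2+K/M)$, and its bracket grows at rate $O(K^2/\eta_t^2)$;
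\item the drift of $U_t$ is at most
\[
\frac{CK}{\eta_t^2}U_t-\frac v{5\eta_t}\bigl(U_t-|I_t|\bigr)+\frac{CK}M .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The drift of $I$ is bounded by Lemma \ref{linear}. By \eqref{discrepancy}, the distribution functions $F,\tilde F$ of two paired leftover measures differ by $O(K\log M)$. Write $\bar\varphi(x)=\langle\varphi(x+u)\rangle$. A paired jump at abscissas $x,\tilde x$ changes $I$ by $\pm\theta(\bar\varphi(x)-\bar\varphi(\tilde x))$, where a missing partner is placed at $+\infty$. For the quantile pairing,
\[
\sum{\rm rate}\cdot|\bar\varphi(x)-\bar\varphi(\tilde x)|\le\int|\bar\varphi'|\,|F-\tilde F|\le\frac{CK\log M}\eta .
\]
Every jump of $I$ is $O(1/\eta)$, so the first claim follows.

The quantity $U$ is a sum over the boxes between the two graphs, so the pairing of distinct boxes does not affect its drift. Replace the true rates by the model rates, and drop the boundary term $O(K/M)$ of \eqref{parts} from the model rates. Do the latter also for the profiles $g^\vee=\max(g,\tilde g)$ and $g^\wedge=\min(g,\tilde g)$. Each replacement costs $O(K/M)$.

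With these rates there is an exact monotonicity. Suppose $g_1\le g_2$, and a box lying under both graphs can be removed from $g_2$ at the corner $c$. Then it can also be removed from $g_1$, and by \eqref{parts}
\begin{equation}\label{monotone}
{\rm rate}(g_1)={\rm rate}(g_2)\exp\int_J\frac{g_2-g_1}{(x-c)^2}\,dx\ \ge\ {\rm rate}(g_2).
\end{equation}
The symmetric statement holds for additions.

Fix a box. We compare the drift of the indicator that it lies between $g$ and $\tilde g$ with the drift of $1_{\{\text{under }g^\vee\}}-1_{\{\text{under }g^\wedge\}}$, where $g^\vee$ and $g^\wedge$ jump at their own rates. If the box is under both graphs, the first drift is $|{\rm rate}(g)-{\rm rate}(\tilde g)|$. The second is ${\rm rate}(g^\wedge)-{\rm rate}(g^\vee)$, which is at least as large. The case of a box above both graphs is symmetric. If the box is between the graphs, then by \eqref{monotone} it is removed from the higher one at least as fast as from $g^\vee$, and added to the lower one at least as fast as to $g^\wedge$. Summing over the boxes gives
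\begin{equation}\label{kato}
\text{drift of }U\le\D(g^\vee)-\D(g^\wedge)-\Gamma+CK/M,
\end{equation}
where $\Gamma\ge0$ is the total slack in these comparisons, each box having weight $\theta\bar\varphi(x_\square)$.

To bound $\Gamma$ from below, consider a box that can be removed from $g^\vee$ at the corner $c$, at rate $r$. Put
\[
\Lambda_\pm=\int_J\frac{(g-\tilde g)_\pm}{(x-c)^2}\,dx .
\]
If the box is under both graphs, the rates for $g^\vee,g,\tilde g,g^\wedge$ are $r$, $re^{\Lambda_-}$, $re^{\Lambda_+}$, $re^{\Lambda_++\Lambda_-}$. Its slack is
\[
r\bigl(e^{\Lambda_++\Lambda_-}-1-|e^{\Lambda_+}-e^{\Lambda_-}|\bigr)\ge r\min(\Lambda_+,\Lambda_-).
\]
If it is under $g$ only, its slack is at least $r(e^{\Lambda_-}-1)$. If it is under $\tilde g$ only, its slack is at least $r(e^{\Lambda_+}-1)$. So the lower bound $r\min(\Lambda_+,\Lambda_-)$ holds in every case. The boxes that can be added to $g^\wedge$ give a further slack of the same form.

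The triangle with vertices $x,c,z$ has area $\eta|x-c|/2\le|x-z||c-z|/2$. Hence $(x-c)^{-2}\ge P_z(x)P_z(c)$, and
\[
\min(\Lambda_+,\Lambda_-)\ge P_z(c)\min_\pm\int(g-\tilde g)_\pm\varphi=\tfrac12P_z(c)\bigl(U-|I|\bigr).
\]
Using \eqref{discrepancy} and $\eta\ge K^2$, we conclude that
\[
\Gamma\ge\tfrac12\bigl(U-|I|\bigr)(j_++j_-)\frac\pi{2\eta}(1-o(1))\ge\frac v{5\eta}\bigl(U-|I|\bigr).
\]
Lemma \ref{linear} bounds the remaining terms in \eqref{kato}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coupling} in the bulk]
Set $I_t=U_t=0$ after killing. The exponents $\cc_2,\cc_3>0$ below do not depend on $\eps$, once it is small. By \eqref{start} and the first part of Lemma \ref{annihilation},
\[
\E|I_t|\le M^{-\cc_2}\qquad\text{for }-s\le t\le-\sqrt s .
\]
Killing only decreases $U$, so the second part gives a differential inequality for $\E U_t$. The integral of $K/\eta_t^2$ over $[-s,0]$ is $o(1)$. With the integrating factor $\eta_t^{-1/5}$ we obtain
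\[
\E U_{-\sqrt s}\le C\bigl(Ks^{-1/10}+M^{-\cc_2}+Ks/M\bigr).
\]
On $[-\sqrt s,0]$ we drop the term containing $U-|I|\ge0$. This gives $\E U_0\le M^{-\cc_3}$.

Take $\cc=\min(\cc_3,1)/4$ and $\eps<\cc/2$. At time $0$ the sites $|k|\le M^\cc$ lie within $CM^\cc$ of $x_*$, by \eqref{site}. A single box between the graphs in this range contributes at least $M^{-2\cc}/C$ to $U_0$. By Markov's inequality, the graphs coincide there outside an event of probability $O(M^{-2\cc})$. Their sites are numbered alike, so the theorem follows.
\end{proof}

\subsection{Coupling at the wall}

At the wall the height is pinned, and no translation is needed. Here $f=\cosh$ and $v=\sin\pi\rho$. Put
\[
z_t=i\eta_t,\qquad \varphi_t(x)=\chi(x)\,\eta_t\Im\frac1{(x-z_t)^2}=\chi(x)\frac{2\eta_t^2x}{(x^2+\eta_t^2)^2}.
\]
Since $\varphi$ is odd and $u$ has a symmetric unimodal density, $\bar\varphi\ge0$ on $(0,\infty)$.

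On all of $[-T,0]$, let common jumps occur together at the smaller rate, and let the other jumps be independent. Kill the pair when rigidity fails. Let $U$ be the sum of $\theta\bar\varphi(x_\square)$ over the boxes between the two lattice paths, without their mirror images. Let $g^\vee,g^\wedge$ be the odd profiles of the upper and lower envelopes of these paths. Then $g^\vee\ge g^\wedge$ on $(0,\infty)$, and $U=\int_0^\infty(g^\vee-g^\wedge)\varphi$.

The monotonicity \eqref{monotone} still holds. A box and its mirror image contribute
\[
\theta\bigl\langle(x_\square+u-c)^{-2}-(x_\square+u+c)^{-2}\bigr\rangle
\]
to the exponent. This is nonnegative, because $x_\square>0$, $c>0$, and the box does not extend over $c$. Here we use \eqref{range}. The proof of part 1 of Lemma \ref{evolution} applies to the model rates, so changing rates by factors $1+O(K/M)$ again costs $O(K/M)$. Thus \eqref{kato} holds with $\Gamma=0$, where $\D(g)$ now denotes the drift of $\int_0^\infty g\varphi_t$ under the model rates.

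Inside $|z|<2M$, the ratio $G_g/G$ is the exponential of an odd holomorphic function. So Lemma \ref{wallsum} also applies to the model rates. Combining it with the Cauchy--Pompeiu formula as in Lemma \ref{linear}, we find that the jump part of $\D(g^\vee)-\D(g^\wedge)$ is
\begin{equation}\label{walljump}
\eta\Im\bigl\langle(\sa G_{g^\vee}-\sa G_{g^\wedge})'(z-\kappa-u)\bigr\rangle+O(K/M).
\end{equation}
By oddness,
\[
D(\zeta):=\int_J\frac{g^\vee-g^\wedge}{(x-\zeta)^2}dx=\int_0^{2M}(g^\vee-g^\wedge)\frac{4x\zeta}{(x^2-\zeta^2)^2}\,dx .
\]
Hence $|D|\le C(U/\eta+K/M)$ on the disc $|\zeta-z|\le\eta/2$. On a slightly smaller disc, for real $d=O(1)$,
\[
(\sa G_{g^\vee}-\sa G_{g^\wedge})(\zeta-d)=-\tfrac12e^{-w}D(\zeta)+O(KU/\eta^2+K/M).
\]
The number $D'(z)$ is real. By Cauchy's estimate, \eqref{walljump} equals $\frac12v\eta D'(z)+O(KU/\eta^2+K/M)$.

Without the cutoff, $U$ would equal $\frac12\eta\Im D(i\eta)$. Since $\dot\eta=-v$, the time dependence of $\varphi$ contributes $-vU/\eta-\frac12v\eta D'(z)+O(K/M)$. Altogether,
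\[
\text{drift of }U\le\Bigl(-\frac v{\eta_t}+\frac{CK}{\eta_t^2}\Bigr)U+\frac{CK}M .
\]
We have $U_{-T}\le CK$. The integrating factor $1/\eta_t$ gives $\E U_0\le CK^3M^{-1/2}$. A box with $x_\square\le CM^\cc$ contributes at least $M^{-3\cc}/C$ to $U_0$, because $x_\square\ge\sigma+\frac12>0$. Markov's inequality finishes the proof of Theorem \ref{coupling}, after decreasing $\cc$ and $\eps$ if necessary. \qed

\section{Bulk and edge limits}

\subsection{Construction of the limit processes}

We prove Theorem \ref{main}. In Definition \ref{rigid} the real part of $w$ can be absorbed into $a$ and $b$, so let $w=i\pi\rho$.

Choose a configuration with $h(x)=\rho x+O(1)$ on $[-L^2,L^2]$ and no rods outside this interval. It has
\[
m_0(z)=w+O(1/\Im z+|z|/L^2),\qquad |z|\le L^2/2 .
\]
Run from it the $\theta$--walk with constant coefficients $a,b$, or the Jacobi walk in the wall case. This \emph{reference walk} is $L^{-1/3}$--flat at scale $L$, with $\gamma=\frac12$. Let $\mathcal Q_L$ be the law of its $\X(L)$.

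Let $L\le L'\le L^2$ and $M=L^{1/4}$. By Corollary \ref{becomesrigid}, the reference walks at scales $L$ and $L'$ both become rigid at scale $M$, with parameters $(w,a,b)$. By Theorem \ref{coupling}, $\mathcal Q_L$ and $\mathcal Q_{L'}$ are within $CM^{-\cc}$ in total variation on $[-M^\cc,M^\cc]$. These errors are summable along $L,L^2,L^4,\dots$. Hence $\mathcal Q_L$ converges to a law $\mathcal Q^{\rho,a,b}$, which does not depend on the choice of the initial configurations. One more application of Theorem \ref{coupling} gives the following statement.
\begin{quote}
$(\ast)$\quad For every rigid walk with parameters $(i\pi\rho,a,b)$, the law of $\X(0)$ is within $CM^{-\cc}$ of $\mathcal Q^{\rho,a,b}$ in total variation on $[-M^\cc,M^\cc]$.
\end{quote}

Rigidity tolerates changes of size $1/M$ in the parameters, so $\mathcal Q^{\rho,a,b}$ is weakly continuous in them. Corollary \ref{becomesrigid} and $(\ast)$ now prove the approximation in Theorem \ref{main}, with mixtures of the laws $\mathcal Q^{\rho',a',b'}$. At the wall $a=b=\frac12$, and we define $\Jac^{\alpha,\beta}_{\theta,\rho}$ to be this limit.

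In the bulk, shifting the sites of a reference walk by one gives another such walk, up to a bounded translation. So $\mathcal Q^{\rho,a,b}$ is translation invariant. In a rigid state, $k$ consecutive sites of the window carry $k\rho/\omega+O(K)$ rods. Taking $k=\lfloor M^\cc\rfloor$ shows that the density is $\rho/\omega$.

It remains to remove the dependence on $(a,b)$. Let $\hat P_\lambda$ be the Jack Laurent polynomials in $n$ variables, normalized to equal $1$ at $(1,\dots,1)$, and put $\xi_i=\lambda_i-\theta i$. The Pieri rule \cite[Chapter VI]{M} reads
\[
(x_1^{\pm1}+\dots+x_n^{\pm1})\hat P_\lambda=\sum_i\prod_{j\ne i}\frac{\xi_i-\xi_j\pm\theta}{\xi_i-\xi_j}\,\hat P_{\lambda\pm e_i}.
\]
Comparing with \eqref{rates}, we see that the generators of $\theta$--walks with constant coefficients commute.

From a reference configuration, run the coefficients $(a,b)$ for time $L$ and then $(a',b')$ for time $L$. After the first stage, site $0$ has moved by $O(L)$. By \eqref{macro}, the state is then $\delta$--flat for some $\delta\to0$, with probability tending to one. The final law therefore converges to $\mathcal Q^{\rho,a',b'}$. Running the stages in the opposite order gives the same law, and the limit $\mathcal Q^{\rho,a,b}$. So the two limits are equal, and we call their common value $\Sine_{\theta,\rho}$. \qed

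\subsection{Jacobi growth}

We prove Theorem \ref{growth}. For $z\in\HH$, equation \eqref{cubic} is a cubic with no real root. For large $z$ its roots are approximately $1-2\theta/z$, $-2z/\tau$ and $\tau/(2z)$. So exactly one root lies in $\HH$, for every $z\in\HH$. Write $\Omega_\tau(z)$ for it.

We always have $|m_t(nz)|\le2\theta/\Im z$. Initially,
\[
m_0(nz)\to m^0(z):=\log\frac{z-\theta}{z+\theta}.
\]
Lemma \ref{evolution} applies with $f'=\sinh$, and gives \eqref{line} at scale $n$ with an error $o(1/n)$. If $\Im z$ is large, Gronwall's inequality yields
\[
m_{nt}\bigl(n(z-t\sinh m^0(z))\bigr)\to m^0(z)
\]
in probability, uniformly for $t\le\tau$. With $\Omega=e^{m^0(z)}$ we have $z=\theta(1+\Omega)/(1-\Omega)$, which leads to \eqref{cubic}. By Vitali's theorem, $m_{nt}(nz)\to\log\Omega_t(z)$ in probability, locally uniformly in $(t,z)\in(0,\tau]\times\HH$. The rescaled height functions converge as well.

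In the first part of the theorem, \eqref{site} now places site $k_n$ at $nx+o(n)$ at all times $\tau n-o(n)$. The root $\Omega_\tau(x+i0)$ is not real, hence simple. So $\Omega_t(z)$ extends continuously to a neighborhood of $(\tau,x)$. Let $L/n\to0$ sufficiently slowly. With probability tending to one, the state at time $\tau n-L$, centered at site $k_n$, is $\delta$--flat at scale $L$ in the sense (B2), with $\delta\to0$ and $w=\log\Omega_\tau(x+i0)$. Condition on this state and apply Theorem \ref{main}.

At $z=0$ the roots of \eqref{cubic} are $-1$ and the solutions of $\Omega+\Omega^{-1}=2-2\theta/\tau$. If $\tau>\theta/2$, the latter are $e^{\pm i\pi\rho}$ with $\cos\pi\rho=1-\theta/\tau$. The same argument, with (W) in place of (B2), proves the second part. \qed

\subsection{Discrete beta--ensembles}

We prove Theorem \ref{ensembles}. Place rods at the $\xi_i$ and define
\[
a(\xi+\tfrac\theta2)=\frac{W_N(\xi+1)}{W_N(\xi)+W_N(\xi+1)},\qquad
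b(\xi+1-\tfrac\theta2)=\frac{W_N(\xi)}{W_N(\xi)+W_N(\xi+1)},
\]
with $0/0=0$. When a distance $d$ between two rods increases by one, its factor in \eqref{gas} is multiplied by
\[
\frac{d+\theta}d\Big/\frac{d+1-\theta}{d+1}.
\]
This is the ratio of the corresponding factors in the forward and backward rates \eqref{rates}. Hence \eqref{gas} is reversible for the $\theta$--walk with these coefficients.

Start the walk in equilibrium. By assumption $m_0(Nz)\to\theta\int\mu(dy)/(y-z)$ in probability, locally uniformly in $\HH$. The density of $\mu$ is at most $1/\theta$, so $y\mapsto y+(1-\theta)\mu((-\infty,y])$ is strictly increasing. Site $k_N$ therefore lies at $Nx+o(N)$.

Let $L/N\to0$ so slowly that this error is $o(L)$, and that $m_0(Nx+L\zeta)\to w$ locally uniformly in $\zeta\in\HH$, both in probability. This is possible by the nontangential convergence. The H\"older constant of the coefficients at scale $L$ is $O((L/N)^\gamma)$, and their sum at the origin tends to $1$. So, with probability tending to one, the walk centered at site $k_N$ is $\delta$--flat in the sense (B1), with $\delta\to0$. Its law at time $L$ is still \eqref{gas}, and Theorem \ref{main} applies. \qed

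\subsection{The Jack--Plancherel measure}

We prove Theorem \ref{plancherel}. Represent $\lambda$ by the rods $[\lambda_i-\theta i,\lambda_i-\theta(i-1)]$, $i\ge1$, at the sites $\lambda_i-i$. Put $N=\sqrt{\theta n}$, and normalize $G$ so that $G(z)\sim N/z$ at infinity. We use two known results.
\begin{itemize}
\item Making one right jump, at the corner $c$ with probability $r_c/N$, takes the Jack--Plancherel measure of each size to that of the next size (Kerov \cite{K}).
\item For sizes $n(1+o(1))$, the stretched and rescaled diagram converges uniformly in probability to the Vershik--Kerov--Logan--Shepp curve (Do\l\c ega--F\'eray \cite{DF}). In our notation this gives $G(Nz)\to(z-\sqrt{z^2-4})/2$.
\end{itemize}
The limit of $m(Nz)$ thus has boundary value $i\phi$ at $2\cos\phi$. The number of rods to the right of $2N\cos\phi$ is $2N(\sin\phi-\phi\cos\phi)/(\pi\theta)+o(N)$. So site $k_n$ lies at $2N\cos\phi+o(N)$.

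The $\theta$--walk with $a\equiv1$ and $b\equiv0$ is Kerov's chain run at the constant total rate $N/\theta$. Only the randomness of its size needs attention. Let $L/N\to0$ slowly, and start from the Jack--Plancherel measure of size $n-\lfloor3LN/(4\theta)\rfloor$. With probability tending to one, the walk centered at site $k_n$ is $\delta$--flat at scale $L$, with $\delta\to0$ and $w=i\phi$. It reaches size $n$ at about time $3L/4$.

Take $\gamma=\frac12$ and $M=L^{1/4}$. Restart the clock at $-T$ when the size reaches $n-\lfloor TN/\theta\rfloor$. Proposition \ref{regular} holds simultaneously for all $t_0\in[L/2,L]$, so the proof of Corollary \ref{becomesrigid} applies at this stopping time. It shows that, for all but $o(1)$ of the starting states, the restarted walk is rigid, with parameters tending to $(i\phi,1,0)$. Its states also remain rigid until time $1$. By $(\ast)$, its law at time $0$ converges to $\Sine_{\theta,\phi/\pi}$.

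On the new clock, the hitting time of size $n$ has mean $O(1/N)$ and variance $O(T/N)$. It therefore lies in $[-N^{-1/3},N^{-1/3}]$ with probability tending to one. By \eqref{discrepancy}, the total jump rate in $[-M,M]$ is $O(M)=O(N^{1/4})$. So with probability tending to one, no jump occurs in this window during that time interval. The diagram of size $n$ then agrees near site $k_n$ with the diagram at time $0$. \qed

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023).
\bibitem{BKMM} J. Baik, T. Kriecherbauer, K. T.-R. McLaughlin, P. D. Miller, \emph{Discrete Orthogonal Polynomials: Asymptotics and Applications}, Princeton University Press, 2007.
\bibitem{BGG} A. Borodin, V. Gorin, A. Guionnet, Gaussian asymptotics of discrete $\beta$-ensembles, \emph{Publ. Math. IH\'ES} 125 (2017).
\bibitem{BK} A. Borodin, J. Kuan, Random surface growth with a wall and Plancherel measures for $O(\infty)$, \emph{Comm. Pure Appl. Math.} 63 (2010).
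\bibitem{BOO} A. Borodin, A. Okounkov, G. Olshanski, Asymptotics of Plancherel measures for symmetric groups, \emph{J. Amer. Math. Soc.} 13 (2000).
\bibitem{BS} A. Borodin, E. Strahov, Correlation kernels for discrete symplectic and orthogonal ensembles, \emph{Comm. Math. Phys.} 286 (2009).
\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{BEY} P. Bourgade, L. Erd\H os, H.-T. Yau, Universality of general $\beta$-ensembles, \emph{Duke Math. J.} 163 (2014).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CK} M. Cerenzia, J. Kuan, Hard-edge asymptotics of the Jacobi growth process, arXiv:1608.06384.
\bibitem{vD} J. F. van Diejen, Properties of some families of hypergeometric orthogonal polynomials in several variables, \emph{Trans. Amer. Math. Soc.} 351 (1999).
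\bibitem{DF} M. Do\l\c ega, V. F\'eray, Gaussian fluctuations of Young diagrams and structure constants of Jack characters, \emph{Duke Math. J.} 165 (2016).
\bibitem{GP} V. Gorin, L. Petrov, Universality of local statistics for noncolliding random walks, \emph{Ann. Probab.} 47 (2019).
\bibitem{GS} V. Gorin, M. Shkolnikov, Multilevel Dyson Brownian motions via Jack polynomials, \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{GH} A. Guionnet, J. Huang, Rigidity and edge universality of discrete $\beta$-ensembles, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{H} J. Huang, $\beta$-nonintersecting Poisson random walks: law of large numbers and central limit theorems, \emph{Int. Math. Res. Not.} (2021).
\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, \emph{Probab. Theory Related Fields} 175 (2019).
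\bibitem{K} S. Kerov, Anisotropic Young diagrams and Jack symmetric functions, \emph{Funct. Anal. Appl.} 34 (2000).
\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, \emph{Adv. Math.} 346 (2019).
\bibitem{L} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{M} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{OO} A. Okounkov, G. Olshanski, Limits of BC-type orthogonal polynomials as the number of variables goes to infinity, \emph{Contemp. Math.} 417 (2006).
\bibitem{P} \AA. Pleijel, On a theorem by P. Malliavin, \emph{Israel J. Math.} 1 (1963).
\bibitem{VV} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, \emph{Invent. Math.} 177 (2009).
\bibitem{X} J. Xu, Airy limit for the Jack process and topological expansion, arXiv:2609.03532.
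\end{thebibliography}

\end{document}
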